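# Finite and infinite Orlov spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Orlov asked in 2008 whether the generation times of the generators of $D^b(\operatorname{coh}X)$ are bounded. We show that they are unbounded for every projective variety of dimension at least two, and for every smooth projective curve of genus at least two. In contrast, we show that they are bounded for every affine local complete intersection, in particular for every smooth affine variety. We also extend the finiteness theorem of Ballard, Favero and Katzarkov for singularity categories from hypersurfaces to all complete intersections. Finally, we show that it fails for isolated singularities in general, even for normal Gorenstein surfaces.

## 1. Introduction

Let $G$ be an object of a triangulated category $\mathcal T$. Write $\langle G\rangle_1$ for the summands of finite sums of shifts of $G$. Write $\langle G\rangle_{m+1}$ for the summands of objects $Y$ that fit into a triangle $Y'\to Y\to Y''\to$ with $Y'\in\langle G\rangle_m$ and $Y''\in\langle G\rangle_1$. The union of these subcategories is $\operatorname{thick}(G)$. Put
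$$\operatorname{level}_G(Y)=\inf\{m: Y\in\langle G\rangle_m\},\qquad \operatorname{gt}(G)=\inf\{m:\langle G\rangle_{m+1}=\mathcal T\}.$$
The object $G$ is a *generator* if $\operatorname{thick}(G)=\mathcal T$, and a *strong generator* if its generation time $\operatorname{gt}(G)$ is finite. The *Orlov spectrum* $\operatorname{OSpec}\mathcal T$ is the set of generation times of strong generators.

Exact functors do not increase levels, and
$$\operatorname{level}_G(Y)\le \operatorname{level}_G(G')\operatorname{level}_{G'}(Y).\tag{1}$$
So if $\mathcal T$ has a strong generator, every generator is strong. By Rouquier [Ro], this applies to $D^b(X)=D^b(\operatorname{coh}X)$ for $X$ separated and of finite type over a perfect field.

For a commutative noetherian ring $R$, we write $D^b(R)=D^b(\operatorname{mod}R)$ and $D_{sg}(R)=D^b(R)/\operatorname{thick}(R)$.

### Previous results

Orlov asked [Or, Question 12]:

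> Is the spectrum of the bounded derived category of coherent sheaves on a smooth quasi-projective scheme bounded? Is it bounded for a non smooth scheme?

He showed that the spectrum is $\{1\}$ for a smooth affine curve and $\{1,2\}$ for $\mathbb P^1$. Ballard, Favero and Katzarkov [BFK], and independently Orlov, showed that it is $\{1,2,3,4\}$ for an elliptic curve in characteristic zero.

A main theorem of [BFK] says that $\operatorname{OSpec}D_{sg}(R)$ is finite for a complete isolated hypersurface singularity over an algebraically closed field of characteristic zero. Takahashi [Ta] extended this to excellent equicharacteristic isolated singularities that are *uniformly dominant*. This means that every nonzero object of $D_{sg}(R)$ builds the residue field in a bounded number of steps. He showed that Burch rings and rings with quasi-decomposable maximal ideal have this property. Further classes, including Golod rings, are treated by Kobayashi–Takahashi [KT] and Kobayashi–Mifune [KM].

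That method cannot apply to complete intersections of codimension at least two, because a module of complexity one does not build the residue field at all. To our knowledge, Orlov's question was open even for $\mathbb A^2$ and $\mathbb P^2$, and no isolated singularity with infinite Orlov spectrum was known.

### New results

**Theorem A.** *Let $k$ be an algebraically closed field. Then $\operatorname{OSpec}D^b(X)$ is infinite in each of the following cases:*

1. *$X$ is an integral projective $k$-scheme of dimension at least $2$;*
2. *$X$ is a smooth connected projective curve of genus at least $2$;*
3. *$X=\operatorname{Spec}k[x,y]/(x,y)^2$.*

Thus both parts of Orlov's question have a negative answer. Together with the computations quoted above, this gives a classification.

**Corollary.** *Over an algebraically closed field of characteristic zero, a smooth connected projective variety has finite Orlov spectrum if and only if it is a point, $\mathbb P^1$, or a curve of genus one.*

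Say that $\mathcal T$ has *uniform levels* if for each object $Y$ there is an integer $N_Y$ such that $\operatorname{level}_G(Y)\le N_Y$ for **every** $G$ with $Y\in\operatorname{thick}(G)$. Applying (1) to one strong generator, if there is any, shows that such a category has finite Orlov spectrum.

**Theorem B.** *Let $R$ be either a complete intersection local ring, or an algebra of finite type over a field that is locally a complete intersection. Then $D^b(R)$ and $D_{sg}(R)$ have uniform levels, and hence finite Orlov spectra. There are also the following explicit bounds.*

1. *If $(R,\mathfrak m,k)$ is a complete intersection local ring of dimension $d$ and codimension $c$, then in both categories one can take $N_k=(c+1)(d+2c+1)$.*
2. *If $R$ is any regular ring of finite dimension $d$, every generator of $D^b(R)$ has generation time at most $d^2+2d$.*

Suppose that $R$ is an excellent equicharacteristic isolated singularity. Liu [Li, Theorem 1.3] proved that the annihilator of $D_{sg}(R)$ contains an $\mathfrak m$-primary ideal $I$, and that for any such ideal
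$$D_{sg}(R)=\langle k\rangle_{(\nu-\operatorname{depth}R+1)\ell}.\tag{2}$$
Here $\nu$ is the minimal number of generators of $I$, and $\ell$ is the Loewy length of $R/I$. If $R$ is also a complete intersection, Theorem B therefore gives
$$\max\operatorname{OSpec}D_{sg}(R)\le (c+1)(d+2c+1)(\nu-d+1)\ell-1 .$$
This is a bound of the Ballard–Favero–Katzarkov type in every codimension and characteristic. No bound exists for general isolated singularities.

**Theorem C.** *The Orlov spectrum of $D_{sg}(R)$ is infinite for*

1. *$R=k[x,y,z]/(x^2,xy,y^2,z^2)$, over any field $k$;*
2. *some normal Gorenstein surface singularity over $\mathbb C$;*
3. *some normal Cohen–Macaulay isolated singularity over $\mathbb C$ of each dimension $d\ge2$.*

The first example has codepth three, which is the least possible among excellent equicharacteristic isolated singularities. Indeed, a local ring of codepth at most two is a complete intersection or Golod [Av, §5.3], so Theorem B or [KM, Ta] applies.

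### Methods

For Theorems A and C we construct generators $S\oplus H_n$. Here $S$ is simple, and $H_n$ admits only scalar maps into itself, even from subobjects obtained by removing $n$ layers of copies of $S$. In a limit as $n\to\infty$, the objects filtered by the $H_n$ form a proper abelian subcategory, which cannot be left in boundedly many steps. The formal ingredient is a version of Ringel's simplification [Ri].

Theorem B rests on a uniform version of the tensor nilpotence theorem of Hopkins and Neeman [Ho, Ne]. Its proof adapts ideas from the Briançon–Skoda theorems of Lipman–Teissier [LT], Huneke [Hu], and Ma–McDonald–R.G.–Schwede [MMRS]: blow up, use a derived splitting, and find a uniform multiplier. We apply it through tensor products of matrix factorizations, which Hirano [Hi] used to classify thick subcategories.

## 2. A criterion for slow generation

**Lemma 2.1.** *Let $\mathcal H$ be a strictly full subcategory of an abelian category, containing $0$ and closed under kernels and cokernels. Let $\mathcal W$ consist of the objects having a finite filtration with factors in $\mathcal H$. Then $\mathcal W$ is closed under extensions, kernels, cokernels and summands.*

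*Proof.* Closure under extensions is clear. Let $f:U\to V$ be a morphism in $\mathcal W$.

First suppose $U\in\mathcal H$, and induct on the length of a filtration of $V$. Choose $V'\subset V$ with a shorter filtration and with $V/V'\in\mathcal H$. Let $g:U\to V/V'$ and $f':\ker g\to V'$ be the induced maps. Then $\ker g$ and $\operatorname{coker}g$ lie in $\mathcal H$. We have $\ker f=\ker f'$ and an exact sequence
$$0\to\operatorname{coker}f'\to\operatorname{coker}f\to\operatorname{coker}g\to0 .$$
So $\ker f$ and $\operatorname{coker}f$ lie in $\mathcal W$.

In general, induct on the length of a filtration of $U$. Choose $U'\subset U$ in $\mathcal H$ such that $U/U'$ has a shorter filtration. By the first case, $V/f(U')\in\mathcal W$. The induced map $\bar f:U/U'\to V/f(U')$ has the same cokernel as $f$, and there is an exact sequence
$$0\to\ker(f|_{U'})\to\ker f\to\ker\bar f\to0 .$$
This completes the induction. Finally, a summand is the kernel of an idempotent. ∎

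Let $\mathcal A$ be a $k$-linear abelian category that is essentially small or a module category, and let $S\in\mathcal A$ be simple. Let $\mathcal S_n$ consist of the objects with a filtration of length at most $n$ whose factors are finite direct sums of copies of $S$. Each $\mathcal S_n$ is closed under subobjects, quotients and finite sums. An extension of an object of $\mathcal S_n$ by an object of $\mathcal S_m$ lies in $\mathcal S_{n+m}$.

**Proposition 2.2.** *Let $Z\neq0$ and $H_1,H_2,\dots$ be objects of $\mathcal A$ such that, for every $n$:*

* **(a)** *$\operatorname{Hom}(S,H_n)=0=\operatorname{Hom}(S,Z)$;*
* **(b)** *for each subobject $H'\subset H_n$ with $H_n/H'\in\mathcal S_n$, the space $\operatorname{Hom}(H',H_n)$ is spanned by the inclusion, and $\operatorname{Hom}(H',Z)=0$.*

*Let $h:\mathcal T\to\mathcal A$ be a covariant or contravariant cohomological functor. Let $Y,G_1,G_2,\dots$ be objects of $\mathcal T$. Suppose that $h(Y)\cong Z$, and that each $h(G_n[i])$ is a summand of a finite sum of copies of $S\oplus H_n$. Then $\operatorname{level}_{G_n}(Y)\to\infty$.*

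*Proof.* Otherwise there are an integer $m$ and an infinite set $I$ with $Y\in\langle G_n\rangle_m$ for all $n\in I$.

In the product category $\mathcal A^I$, let $\mathcal N$ consist of the sequences $(M_n)$ for which there is an $N$ with $M_n\in\mathcal S_N$ for all but finitely many $n$. This is a Serre subcategory. Put $\mathcal Q=\mathcal A^I/\mathcal N$. Let $\mathcal H\subset\mathcal Q$ be the strictly full subcategory on the sequences $(H_n^{a_n})$, where the integers $a_n\ge0$ are arbitrary.

*Step 1: morphisms in $\mathcal H$.* A morphism $(H_n^{a_n})\to(H_n^{b_n})$ in $\mathcal Q$ is represented by maps
$$f_n:M_n\to H_n^{b_n}/K_n,$$
where $M_n\subset H_n^{a_n}$ and both $(H_n^{a_n}/M_n)$ and $(K_n)$ lie in $\mathcal N$. Choose $N$ such that $H_n^{a_n}/M_n$ and $K_n$ lie in $\mathcal S_N$ for all large $n$. We may ignore the other indices, and also those with $n<N$.

By (a), $K_n=0$. Let $H'_{n,j}$ be the intersection of $M_n$ with the $j$th copy of $H_n$. Then $H_n/H'_{n,j}\in\mathcal S_N\subset\mathcal S_n$. By (b), the restriction of $f_n$ to $\bigoplus_jH'_{n,j}$ is given by a matrix over $k$.

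The quotient $H_n^{a_n}/\bigoplus_jH'_{n,j}$ lies in $\mathcal S_N$. So our morphism is equal in $\mathcal Q$ to a sequence of matrices over $k$. The kernel and cokernel of such a matrix are sums of copies of $H_n$. Hence $\mathcal H$ is closed under kernels and cokernels. Let $\mathcal W\subset\mathcal Q$ be the category given by Lemma 2.1.

The same argument, using $\operatorname{Hom}(H',Z)=0$, shows that every morphism from an object of $\mathcal H$ to the constant sequence $(Z)$ is zero. By (a), $(Z)$ is nonzero in $\mathcal Q$. Every nonzero object of $\mathcal W$ has a nonzero subobject in $\mathcal H$. Therefore $(Z)\notin\mathcal W$.

*Step 2: bounded level.* We claim that for each fixed $j$, if $Y_n\in\langle G_n\rangle_j$ for all $n\in I$, then $(h(Y_n))\in\mathcal W$.

For $j=1$, this sequence is a summand of some $(S^{a_n}\oplus H_n^{a_n})$, which is isomorphic to $(H_n^{a_n})$ in $\mathcal Q$.

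For the inductive step, write $Y_n$ as a summand of the middle term of a triangle whose outer terms lie in $\langle G_n\rangle_{j-1}$ and $\langle G_n\rangle_1$. The long exact sequences give a five-term exact sequence in $\mathcal Q$ whose four outer terms lie in $\mathcal W$. By Lemma 2.1, the middle term and its summands lie in $\mathcal W$. This proves the claim.

Taking $j=m$ and $Y_n=Y$ gives $(Z)\in\mathcal W$, a contradiction. ∎

## 3. Projective varieties

By Rouquier's theorem, it suffices in each case to find generators $G_n$ to which Proposition 2.2 applies.

### Proof of Theorem A(1)

There is a torsion-free coherent sheaf $P$ that generates $D^b(X)$. To find one, take the direct sum of the cohomology sheaves of a generator, and write it as a quotient $V/V'$ of a vector bundle. Then put $P=V\oplus V'$.

Choose a smooth closed point $x$ at which $P$ is free. Let $(\mathcal O,\mathfrak m)$ be its local ring, and write $P_x=\mathcal O^\rho$. The algebra $E=\operatorname{End}(P)$ is finite-dimensional over $k$. Since $P$ is torsion-free, $E$ embeds in $M_\rho(\mathcal O)$.

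*There is a vector $v\in P_x$ such that every $\varphi\in E$ with $\varphi(v)\in k(X)v$ is a scalar.* Let $U\subset\mathcal O$ be the $k$-span of the matrix entries of the elements of $E$. As $U$ is finite-dimensional, $U\cap\mathfrak m^r=0$ for some $r$. Choose $0\ne t\in\mathfrak m^r$ and put $v=(1,t,\dots,t^{\rho-1})$.

In a nontrivial relation $\sum u_jt^j=0$ with $u_j\in U$, the first nonzero $u_j$ would lie in $U\cap t\mathcal O=0$. Hence $\varphi\mapsto\varphi(v)$ is injective on $E$. Now suppose $\varphi(v)=\lambda v$ with $\lambda\in k(X)$. Then $\lambda$ is a root of the minimal polynomial of $\varphi$ over $k$, so $\lambda\in k$. Injectivity gives $\varphi=\lambda$, as required.

Fix $n$, and consider the decreasing sequence of subspaces
$$E_s=\{\varphi\in E:\ \mathfrak m^n\varphi(v)\subset\mathcal Ov+\mathfrak m^sP_x\}.$$
By Krull's intersection theorem, any $\varphi\in\bigcap_sE_s$ satisfies $\mathfrak m^n\varphi(v)\subset\mathcal Ov$, and so is a scalar. Thus $E_s=k$ for some $s=s(n)$. Define
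$$H_n=\ker\bigl(P\to P_x/(\mathcal Ov+\mathfrak m^{s}P_x)\bigr),\qquad S=k(x),\qquad G_n=S\oplus H_n .$$
Since $P/H_n$ has finite length and is supported at $x$, we have $P\in\operatorname{thick}(G_n)$. So $G_n$ is a generator.

Let $Z=\mathcal O_X(-m)$, with $m$ so large that $\operatorname{Hom}(P,Z)=0$. We verify (a) and (b) in $\operatorname{coh}X$. Condition (a) holds because $H_n$ and $Z$ are torsion-free.

Let $H'\subset H_n$ satisfy $H_n/H'\in\mathcal S_n$. Then $\mathfrak m^nv\subset H'_x$, and $P/H'$ is a finite length sheaf supported at $x$. Both $P$ and $Z$ have depth $\dim X\ge2$ at $x$. Hence $\operatorname{Ext}^i(P/H',P\oplus Z)=0$ for $i=0,1$, and therefore
$$\operatorname{Hom}(H',P)=E,\qquad \operatorname{Hom}(H',Z)=\operatorname{Hom}(P,Z)=0.$$
If $\varphi\in E$ maps $H'$ into $H_n$, then $\varphi\in E_s=k$. This proves (b).

Apply Proposition 2.2 with $h$ the zeroth cohomology sheaf and $Y=Z$. It gives $\operatorname{gt}(G_n)\to\infty$. ∎

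### Proof of Theorem A(2)

Let $g\ge2$ be the genus, and write $\mathcal O=\mathcal O_X$. Fix a closed point $p$. Put $E_0=\mathcal O(p)$, with its canonical section $s_0:\mathcal O\to E_0$. We have $h^0(E_0)=1$ and $h^1(E_0)=g-1>0$. The map $H^1(\mathcal O)\to H^1(E_0)$ is surjective, so we can choose $\xi\in H^1(\mathcal O)$ with $s_{0*}\xi\ne0$.

Inductively, choose extensions
$$0\to\mathcal O\xrightarrow{s_i}E_i\to E_{i-1}\to0$$
whose classes $e_i$ satisfy $s_{i-1}^*e_i=\xi$. This is possible because $s_{i-1}$ is injective and $\operatorname{Ext}^2$ vanishes on $X$. These bundles have three properties.

**(i)** *$\operatorname{Hom}(\mathcal O,E_i)=ks_i$.* This follows by induction, since the connecting map sends $s_{i-1}$ to $\xi\neq0$.

**(ii)** *$\operatorname{Hom}(E_n,E_0)$ is spanned by the projection.* Let $n\geq1$ and $\varphi:E_n\to E_0$. Write $\varphi s_n=\lambda s_0$. Since $\lambda s_0$ extends over $E_n$, we have $\lambda s_{0*}e_n=0$. Pulling back along $s_{n-1}$ gives $\lambda s_{0*}\xi=0$, so $\lambda=0$. Thus $\varphi$ factors through $E_{n-1}$, and induction applies.

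**(iii)** *$\operatorname{Hom}(E_n,\mathcal O)=0$, and $\operatorname{Hom}(E_n,E_i)$ is spanned by the projection for $0\le i\le n$.* A map $E_n\to\mathcal O\subset E_0$ is not surjective onto $E_0$, so it is zero by (ii). Given a map $E_n\to E_i$, use (ii) to subtract a multiple of the projection so that the image lies in $\ker(E_i\to E_0)$. This kernel is an iterated extension of copies of $\mathcal O$, so the resulting map is zero.

We next make $\mathcal O$ simple by tilting [HRS]. Let $\mathcal C\subset D^b(X)$ consist of the complexes $M$ with cohomology in degrees $-1$ and $0$ such that:

* all Harder–Narasimhan slopes of $H^{-1}(M)$ are negative;
* all Harder–Narasimhan slopes of $H^0(M)$ lie in $[0,\infty]$, where torsion sheaves have slope $\infty$.

This is the heart of a bounded t-structure. Every $M\in\mathcal C$ has degree at least $0$. If its degree is $0$, then $M$ is a vector bundle placed in cohomological degree $0$. Additivity of degree and rank now shows that $S=\mathcal O$ is simple in $\mathcal C$.

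The skyscraper sheaf $\mathcal O_p$ and all the $E_i$ lie in $\mathcal C$, and the sequences defining the $E_i$ are exact in $\mathcal C$. Suppose that $K\subset E_n$ is a subobject in $\mathcal C$ with $K\in\mathcal S_n$. By (i), the first nonzero step of its filtration is $s_n(\mathcal O)$. Repeating this in the quotient identifies $E_n\to E_n/K$ with the projection $E_n\to E_i$ for some $0\le i\le n$.

Take $\mathcal A=\mathcal C^{op}$, $H_n=E_n$ and $Z=\mathcal O_p$. Conditions (a) and (b) follow from (iii) and the fact that $\mathcal O_p$ has no nonzero map to a vector bundle.

Put $G_n=\mathcal O\oplus E_n$. Then $\operatorname{thick}(G_n)$ contains $\mathcal O(p)$ and $\mathcal O_p$, and hence every $\mathcal O(mp)$. So $G_n$ is a generator [Or, Theorem 4]. Apply Proposition 2.2 to $Y=\mathcal O_p$ and the zeroth cohomology functor of the t-structure, viewed as a contravariant functor to $\mathcal A$. It gives $\operatorname{gt}(G_n)\to\infty$. ∎

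## 4. Local rings with infinite spectrum

In this section $k$ is any field and $A=k[x,y]/(x,y)^2$.

### Proof of Theorem A(3)

The Yoneda algebra $\operatorname{Ext}^*_A(k,k)$ is the free algebra $F=k\langle\xi,\eta\rangle$ on two generators of degree one. Let $\mathfrak f=(\xi,\eta)$ and $S=F/\mathfrak f$. We regard
$$h(Y)=\bigoplus_i\operatorname{Hom}_{D^b(A)}(Y,k[i])$$
as an ungraded left $F$-module. This is a contravariant cohomological functor, with $h(Y[1])\cong h(Y)$, $h(k)=F$ and $h(A)=S$.

For $n\geq1$, consider the sets of words
$$U_n=\{\xi^{n+1},\ \eta,\ \eta\xi,\ \dots,\ \eta\xi^{n-1}\},\qquad U'_n=U_n\cup\{\eta\xi^n\}.$$
No word in $U'_n$ is a suffix of another, so the sum $\sum_{u\in U'_n}Fu$ is direct. Define $X_n$ by a triangle
$$X_n\to k\xrightarrow{(u)}\bigoplus_{u\in U_n}k[\deg u]\to,$$
and define $X'_n$ in the same way from $U'_n$. The long exact sequences give
$$H_n:=h(X_n)=F\Big/\sum_{u\in U_n}Fu,\qquad h(X'_n)=F\Big/\sum_{u\in U'_n}Fu .$$

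The second module has basis $1,\xi,\dots,\xi^n$. So $X'_n$ has a finite minimal free resolution, and it is perfect. The octahedral axiom gives a triangle $X'_n\to X_n\to k[n+1]\to$. Hence $G_n=A\oplus X_n$ builds $k$, and it is a generator of $D^b(A)$.

The module $H_n$ has a basis consisting of $1,\xi,\dots,\xi^n$ and the words ending in $\eta\xi^n$. The kernel of $\xi$ on $H_n$ is $k\xi^n$, and $\eta\xi^n\ne0$. So (a) holds with $Z=F$.

If $H_n/H'\in\mathcal S_n$, then $\xi^n\in H'$. A map $\varphi:H'\to H_n$ sends $\xi^n$ to an element killed by $\xi$, say $\lambda\xi^n$. Subtract $\lambda$ times the inclusion from $\varphi$. The difference factors through $H'/F\xi^n$, which is killed by $\mathfrak f^n$. By (a), the difference is zero. Since $\xi$ acts injectively on $F$, the same argument gives $\operatorname{Hom}(H',F)=0$.

Thus (b) holds, and Proposition 2.2 gives $\operatorname{level}_{G_n}(k)\to\infty$. ∎

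### Singularity categories

**Theorem 4.1.** *Let $B$ be a finite-dimensional commutative local $k$-algebra with residue field $k$. Suppose that $x,y\in\mathfrak m_B$ are linearly independent modulo $\mathfrak m_B^2$ and satisfy $x^2=xy=y^2=0$.*

*Let $(R,\mathfrak m,k)$ be an excellent equicharacteristic isolated singularity. Suppose that*
$$R/(a_1,\dots,a_d)\cong B[z]/(z^2)$$
*for a regular sequence $a_1,\dots,a_d$, with $d\geq0$, that is linearly independent modulo $\mathfrak m^2$. Then $\operatorname{OSpec}D_{sg}(R)$ is infinite.*

*Proof.* By (2), $k$ is a strong generator of $D_{sg}(R)$. It therefore suffices to find objects with respect to which the level of $k$ is finite but unbounded.

*Step 1: the case $d=0$.* Put $C=k[z]/(z^2)$, so that $R=B\otimes C$, with tensor products taken over $k$. The subalgebra $k\oplus kx\oplus ky$ of $B$ is isomorphic to $A$. Its inclusion has an algebra retraction $B\to B/\mathfrak m_B^2\to A$.

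We have $\operatorname{Ext}^*_C(k,k)=k[\zeta]$ with $\deg\zeta=1$. By the Künneth formula, $\operatorname{Ext}^*_{A\otimes C}(k,k)$ is the graded tensor product $F\otimes k[\zeta]$. The element $t=\zeta^2$ commutes with $F$. For $Y\in D^b(A\otimes C)$, define the $F$-module
$$\bar h(Y)=\operatorname{Ext}^*_{A\otimes C}(Y,k)\big/(t-1)\operatorname{Ext}^*_{A\otimes C}(Y,k).$$
The element $t-1$ acts injectively on every graded $k[t]$-module. So reduction modulo $t-1$ is exact on such modules, and $\bar h$ is cohomological. We have $\bar h(Y[1])\cong\bar h(Y)$. For $M\in D^b(A)$, the Künneth formula gives
$$\bar h(M\otimes k)\cong h(M)^{\oplus2},\qquad \bar h(M\otimes C)=0 .$$

Precompose $\bar h$ with restriction along $A\otimes C\subset R$. The resulting functor kills $R=B\otimes C$ and its shifts, so it descends to $D_{sg}(R)$.

View $G_n=A\oplus X_n$ as an $R$-complex through $R\to B\to A$. Then $k\in\operatorname{thick}(G_n)$. Our functor sends each $G_n[i]$ to $(S\oplus H_n)^{\oplus2}$, and sends $k$ to $F^{\oplus2}$. Proposition 2.2 with $Z=F^{\oplus2}$ shows that $\operatorname{level}_{G_n}(k)\to\infty$ in $D_{sg}(R)$.

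*Step 2: lifting.* Let $(R',\mathfrak m',k)$ be any noetherian local ring. Let $a\in\mathfrak m'\setminus\mathfrak m'^2$ be a nonzerodivisor, and put $R''=R'/(a)$. As in the proof of [Ta, Theorem 6.2], restriction and derived base change induce exact functors
$$\Psi:D_{sg}(R'')\to D_{sg}(R'),\qquad \Phi:D_{sg}(R')\to D_{sg}(R'').$$

Every $G\in D_{sg}(R'')$ is isomorphic to a shift of a module $M$. The complex $R''\otimes^{\mathbf L}_{R'}M$ has just two homology modules, both isomorphic to $M$. Hence $\Phi\Psi G\in\langle G\rangle_2$. Also $k\cong\mathfrak m'[1]$ in $D_{sg}(R')$, and
$$\Phi(\mathfrak m')=\mathfrak m'/a\mathfrak m'\cong k\oplus\mathfrak m'/(a).$$
It follows that $\operatorname{level}_G(k)\le2\operatorname{level}_{\Psi G}(k)$. On the other hand, $\operatorname{level}_{\Psi G}(k)\le\operatorname{level}_G(k)$. So finite but unbounded levels of $k$ lift from $R''$ to $R'$. Apply this $d$ times. ∎

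### Proof of Theorem C

For (1), take $B=A$ and $d=0$ in Theorem 4.1.

For (2), let $\Gamma$ be the homogeneous coordinate ring of an elliptic normal curve of degree six in $\mathbb P^5_{\mathbb C}$. It is Gorenstein, with Hilbert series $(1+4s+s^2)/(1-s)^2$. Let $a,b$ be general linear forms, and put $B=\Gamma/(a,b)$.

Multiplication $B_1\times B_1\to B_2\cong\mathbb C$ is a symmetric bilinear form on a four-dimensional complex vector space. It has a totally isotropic plane, and a basis of this plane provides $x$ and $y$.

Let $R$ be the local ring of $\Gamma[z]/(z^2-ab)$ at the vertex. This is the cone over a double cover of the elliptic curve branched at twelve distinct points. The cover is smooth, so $R$ is a two-dimensional Gorenstein isolated singularity, and in particular it is normal. Since $R/(a,b)=B[z]/(z^2)$, Theorem 4.1 applies.

For (3), let $\Gamma$ be the homogeneous coordinate ring of a smooth rational normal scroll of dimension $d-1$ and codimension at least two. It is Cohen–Macaulay of minimal multiplicity. For a linear system of parameters $a_1,\dots,a_d$, the ring $B=\Gamma/(a_1,\dots,a_d)$ has $\mathfrak m_B^2=0$ and embedding dimension at least two.

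By Bertini's theorem, a general linear combination $q$ of the $a_i^2$ defines a smooth divisor on the scroll. The vertex of $\Gamma[z]/(z^2-q)$ is then a normal Cohen–Macaulay isolated singularity of dimension $d$, and Theorem 4.1 applies. ∎

## 5. Uniform nilpotence

Let $\Lambda$ be a commutative noetherian ring. By a *flat dg algebra* we mean an associative unital $\mathbb Z/2$-graded dg $\Lambda$-algebra $\mathcal B$ that is flat as a $\Lambda$-module. We impose no finiteness or commutativity condition on $\mathcal B$. A cycle $z\in\mathcal B$ *vanishes over* a commutative $\Lambda$-algebra $\Lambda'$ if $z\otimes1$ is a boundary in $\mathcal B\otimes_\Lambda\Lambda'$. Fields count as valuation rings.

**Theorem 5.1.** *Let $\Lambda$ be quasi-excellent of finite Krull dimension, and let $J\subset\Lambda$ be an ideal. There is an integer $N=N(\Lambda,J)\geq1$ with the following property. Let $\mathcal B$ be a flat dg algebra with $J\cdot H(\mathcal B)=0$. Let $z\in\mathcal B$ be an even cycle that vanishes over every valuation ring that is a $\Lambda/J$-algebra. Then $z^N$ is a boundary.*

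*If $J$ is generated by a regular sequence, possibly empty, and $\Lambda/J$ is regular of dimension $\delta$, one can take $N=\delta+1$. In this case quasi-excellence is not needed.*

We use two published results.

**Derived splitting** (Bhatt [Bh]). If $\Lambda$ is regular and $Y\to\operatorname{Spec}\Lambda$ is proper and surjective, then $\Lambda\to R\Gamma(Y,\mathcal O_Y)$ has a left inverse in $D(\Lambda)$. We need only the birational case, for which see also [MMRS, §3].

**Weak local uniformization** (Gabber [ILO, Exposé VII, Théorème 1.1], with the standard form of alteration coverings from [ILO, Exposé II, §3]). Let $\Lambda$ be a quasi-excellent domain. There are a proper surjection $Y\to\operatorname{Spec}\Lambda$ and finitely many regular $\Lambda$-schemes $V_i$ of finite type such that every point of $Y$ has an open neighbourhood with a $\Lambda$-morphism to some $V_i$. For $\Lambda$ of finite type over a field, this already follows from de Jong's alterations [dJ].

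**Lemma 5.2.** *Let $Y$ be a separated $\Lambda$-scheme covered by $m$ affine open sets. Let $\gamma\in\Lambda$, and suppose that multiplication by $\gamma$ on $\Lambda$ factors in $D(\Lambda)$ through the natural map $\Lambda\to R\Gamma(Y,\mathcal O_Y)$. If an even cycle $z$ in a flat dg algebra $\mathcal B$ vanishes over every local ring of $Y$, then $\gamma z^m$ is a boundary.*

*Proof.* Let $C^\bullet$ be the ordered Čech complex of $\mathcal O_Y$ for the cover. With the cup product, it is a dg algebra concentrated in degrees $0,\dots,m-1$. It represents $R\Gamma(Y,\mathcal O_Y)$.

Homology commutes with localization, so $z$ vanishes over the coordinate ring of each affine open set. Choose an odd element $b\in\mathcal B\otimes C^0$ with $(d_{\mathcal B}\otimes1)b=z\otimes1$. Subtracting the total differential of $b$ shows that $z\otimes1$ is homologous, in the dg algebra $\mathcal B\otimes C^\bullet$, to a cycle $z'\in\mathcal B\otimes C^1$. We have $(z')^m\in\mathcal B\otimes C^m=0$. So $z^m\otimes1$ is a boundary.

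A bounded acyclic complex of $\Lambda$-modules has a finite filtration with contractible factors. Since $\mathcal B$ is flat, tensoring such a complex with $\mathcal B$ gives an acyclic complex. Thus $H(\mathcal B\otimes-)$ defines a functor on $D^b(\operatorname{Mod}\Lambda)$. Apply it to the factorization of $\gamma$. This shows that multiplication by $\gamma$ on $H(\mathcal B)$ factors through $H(\mathcal B)\to H(\mathcal B\otimes C^\bullet)$, which kills $[z^m]$. ∎

*Proof of Theorem 5.1.* The hypotheses on $(\mathcal B,z)$ are preserved by base change. For the condition on $J$, note that it says that $a\cdot1$ is a boundary for each $a\in J$.

*Step 1: $J=0$ and $\Lambda$ is regular of dimension $\delta$.* We may assume that $\Lambda$ is a domain, with fraction field $K$. Let $V$ be a valuation ring of $K$ containing $\Lambda$. Since $z$ vanishes over $V$, it vanishes over a finitely generated $\Lambda$-subalgebra of $V$.

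The space of these valuation rings is quasi-compact [Ma, Theorem 10.5]. So there are finitely many finitely generated subalgebras $\Lambda_i\subset K$ such that $z$ vanishes over each $\Lambda_i$, and every $V$ contains some $\Lambda_i$.

Let $g_1,\dots,g_s\in K$ be a list containing generators of all the $\Lambda_i$. Let $Y\subset(\mathbb P^1_\Lambda)^s$ be the reduced closure of the $K$-point $(g_1,\dots,g_s)$. It is projective and birational over $\Lambda$, and $\dim Y\le\delta$.

Given $y\in Y$, choose a valuation ring $V$ of $K$ dominating $\mathcal O_{Y,y}$. For each $j$, either $g_j\in\mathcal O_{Y,y}$ or $g_j^{-1}\in\mathfrak m_y$. The second case is impossible if $g_j\in V$. Hence $\mathcal O_{Y,y}$ contains some $\Lambda_i$, and $z$ vanishes over $\mathcal O_{Y,y}$.

Every finite subset of $Y$ lies in an affine open set. Choose affine open sets successively, each containing the generic points of the complement of the earlier ones. The dimension of the complement drops each time, so $\delta+1$ of them cover $Y$. Derived splitting and Lemma 5.2 with $\gamma=1$ show that $z^{\delta+1}$ is a boundary.

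*Step 2: $J=0$ and $\Lambda$ is general.* The zero ring is trivial. By noetherian induction, we may assume the result for $\Lambda/(a)$ whenever $a\neq0$. Call the resulting exponent $N_a$. Then $z^{N_a}$ is homologous to a cycle in $a\mathcal B$.

If $\Lambda$ is not a domain, fix nonzero elements $a,b$ with $ab=0$. Then $z^{N_a+N_b}$ is a boundary.

Suppose that $\Lambda$ is a domain with fraction field $K$. Fix $Y$ and the $V_i$ given by weak local uniformization. Let $\delta$ bound the dimensions of the $V_i$, and cover $Y$ by $m$ affine open sets.

The complex $R\Gamma(Y,\mathcal O_Y)$ has bounded, finitely generated cohomology. The map from $\Lambda$ to this complex has a left inverse after tensoring with $K$, because the generic fibre of $Y$ is nonempty. Morphisms in $D^b(\operatorname{mod}\Lambda)$ commute with localization. Clearing denominators therefore gives an element $\gamma\ne0$ as in Lemma 5.2. Note that $\delta$, $m$ and $\gamma$ depend only on $\Lambda$.

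By Step 1, $z^{\delta+1}$ vanishes over every local ring of every $V_i$. So it vanishes over every local ring of $Y$. By Lemma 5.2, $\gamma z^{(\delta+1)m}$ is a boundary.

On the other hand, $z^{N_\gamma}$ is homologous to a cycle $\gamma w$. Flatness gives $dw=0$. Hence $z^{(\delta+1)m+N_\gamma}$ is homologous to $(\gamma z^{(\delta+1)m})w$, which is a boundary.

*Step 3: $J$ is general.* Let $a\in J$, and choose $s\geq0$ with $\operatorname{ann}(a^s)=\operatorname{ann}(a^{s+1})$. We claim that any cycle $u$ that vanishes over $\Lambda/(a^{s+1})$ is a boundary.

Write $u=db+a^{s+1}w$. Then $a^{s+1}dw=0$, and flatness gives $a^sdw=0$. So $a^sw$ is a cycle. Since $aH(\mathcal B)=0$, the element $a^{s+1}w$ is a boundary. This proves the claim.

Apply the claim successively to a set of generators of $J$, passing to the quotient ring each time. We obtain an ideal $J'$, depending only on $\Lambda$ and these generators, with $\sqrt{J'}=\sqrt J$ and with
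$$H(\mathcal B)\to H(\mathcal B/J'\mathcal B)$$
injective. A map from $\Lambda$ to a valuation ring that kills $J'$ also kills $J$. So $N(\Lambda/J',0)$ has the required property.

For a regular sequence we can take $s=0$ at each stage. Then $J'=J$, and Step 1 gives the last assertion of the theorem. ∎

## 6. Complete intersections

Let $Q$ be a regular ring of finite Krull dimension. Let $f_1,\dots,f_c$ be a regular sequence in $Q$, and put $R=Q/(f_1,\dots,f_c)$. Define
$$\Lambda=Q[\chi_1,\dots,\chi_c],\qquad \deg\chi_i=2,\qquad W=\sum_i f_i\chi_i,\qquad r=\dim Q+c .$$

For $w\in\Lambda$ of degree two, let $\operatorname{MF}(w)$ be the homotopy category of finitely generated graded projective $\Lambda$-modules with a degree one endomorphism $d$ satisfying $d^2=w$. With the usual sign rules, tensor product over $\Lambda$ gives a functor
$$\operatorname{MF}(w)\times\operatorname{MF}(w')\to\operatorname{MF}(w+w')$$
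that is exact in each variable. The dual $(-)^\vee$ sends $\operatorname{MF}(w)$ to $\operatorname{MF}(-w)$.

Burke and Stevenson [BS, §7] construct a triangle equivalence
$$D^b(R)\simeq\operatorname{MF}(W).\tag{3}$$
Their graded matrix factorizations are the objects above, split into even and odd parts. For $c=0$, (3) says that every object of $D^b(Q)$ is perfect.

Since $\Lambda$ lies in even degrees, an object of $\operatorname{MF}(0)$ is also a $\mathbb Z/2$-graded complex over the ungraded ring $\Lambda$. This is how we apply Theorem 5.1. We first record a standard fact.

**Lemma 6.1.** *If $P\in\operatorname{MF}(0)$ and $G\in\operatorname{MF}(W)$, then $P\otimes G\in\langle G\rangle_{r+1}$.*

*Proof.* It suffices to show that $P\in\langle\Lambda\rangle_{r+1}$. The ring $\Lambda$ has global dimension $r$. The cycles of an acyclic object of $\operatorname{MF}(0)$ form a syzygy module of arbitrarily high order, and so are projective. Thus acyclic objects are contractible.

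If $H(P)$ is projective, lifting it to the cycles gives a quasi-isomorphism $H(P)\to P$. So $P\in\langle\Lambda\rangle_1$.

Otherwise, choose a finite graded free module $L$ with zero differential and a map $L\to P$ that is surjective on homology. The homology of its cone is a shifted syzygy of $H(P)$. Induction on the projective dimension of $H(P)$, which is at most $r$, finishes the proof. ∎

Fix $Y\in\operatorname{MF}(W)$. Let $\mathcal E=\operatorname{End}_\Lambda(Y)$ be its dg endomorphism algebra, and put
$$J_Y=\operatorname{ann}_\Lambda H(\mathcal E).$$

**Proposition 6.2.** *Let $N$ have the property in Theorem 5.1 for the pair $(\Lambda,J_Y)$. If $Y\in\operatorname{thick}(G)$, then $Y\in\langle G\rangle_{N(r+1)}$.*

*Proof.* Put $P=G^\vee\otimes G\cong\operatorname{End}_\Lambda(G)$, an object of $\operatorname{MF}(0)$. Let $M$ be the cone of the evaluation map $P^\vee\otimes P\to\Lambda$. Let $z\in M$ be the image of $1\in\Lambda$. It is a cycle of degree zero, which we also view as a morphism $\Lambda\to M$.

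*Step 1: $H(P\otimes\kappa(\mathfrak p))\ne0$ for every prime $\mathfrak p\supset J_Y$, homogeneous or not.* Suppose this homology vanishes. Lift a contracting homotopy to an odd endomorphism $\sigma$ of $P_{\mathfrak p}$. By Nakayama's lemma, $d\sigma+\sigma d$ is an automorphism, so $P_{\mathfrak p}$ is acyclic.

Hence $a\cdot\mathrm{id}_G$ is null-homotopic for some $a\notin\mathfrak p$. Replacing $a$ by a suitable homogeneous component, we may assume it is homogeneous. The objects on which some power of $a$ acts as zero form a thick subcategory. So a power of $a$ lies in $J_Y\subset\mathfrak p$, a contradiction.

*Step 2: $z$ is a boundary in $M\otimes V$ for every valuation ring $V$ over $\Lambda/J_Y$.* Let $K$ be the fraction field of $V$, and put $P_V=P\otimes V$. Let $Z\subset P_V$ be the cycles. Let $B\subset Z$ consist of the elements that become boundaries over $K$.

Finitely generated torsion-free $V$-modules are free. So $P_V/Z$ is free, and $Z$ is a finitely generated summand of $P_V$. Likewise $Z/B$ is a free summand of $P_V/B$. It is nonzero by Step 1.

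We can therefore choose an element $u\in Z$ and a linear form $\lambda:P_V\to V$, homogeneous of the same parity, with $\lambda(B)=0$ and $\lambda(u)=1$. Then $\lambda\otimes u$ is an even cycle whose evaluation is $1$. Thus $z$ is a boundary in the cone $M\otimes V$.

*Step 3: nilpotence.* Form the flat dg algebra
$$\mathcal B=\Bigl(\bigoplus_{j\ge0}M^{\otimes j}\Bigr)\otimes\mathcal E,$$
where the first factor is the tensor algebra of $M$. For $a\in J_Y$, the element $a\cdot1$ is a boundary in $\mathcal E$. So $J_YH(\mathcal B)=0$.

By Step 2 and the choice of $N$, the cycle $(z\otimes\mathrm{id}_Y)^N$ is a boundary. It lies in the direct summand
$$M^{\otimes N}\otimes\mathcal E=\operatorname{Hom}_\Lambda(Y,M^{\otimes N}\otimes Y).$$
The degree $-1$ component of an element bounding it is a null-homotopy. Hence the morphism
$$z^{\otimes N}\otimes\mathrm{id}_Y:\ Y\longrightarrow M^{\otimes N}\otimes Y\tag{4}$$
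is zero in $\operatorname{MF}(W)$.

*Step 4: counting cones.* The morphism (4) is a composite of $N$ maps $M^{\otimes j}\otimes Y\to M^{\otimes(j+1)}\otimes Y$. The cone of each is a shift of
$$P^\vee\otimes P\otimes M^{\otimes j}\otimes Y\ \cong\ \bigl(P^\vee\otimes M^{\otimes j}\otimes G^\vee\otimes Y\bigr)\otimes G .$$
The object in parentheses lies in $\operatorname{MF}(0)$. By Lemma 6.1, each of these cones lies in $\langle G\rangle_{r+1}$.

By the octahedral axiom, the cone of (4) lies in $\langle G\rangle_{N(r+1)}$. Since (4) is zero, $Y[1]$ is a summand of this cone. ∎

### Proof of Theorem B

Suppose first that $R=Q/(f_1,\dots,f_c)$ as above, with $Q$ excellent. Then $\Lambda$ is excellent of finite dimension. The integer $N(\Lambda,J_Y)(r+1)$ does not depend on $G$. So (3), Theorem 5.1 and Proposition 6.2 show that $D^b(R)$ has uniform levels.

Every ring $R$ in the first assertion of Theorem B has a faithfully flat map to a finite product of rings of this kind. In the local case, take the completion. In the finite type case, take a finite Zariski cover by complete intersections in smooth affine schemes.

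Letz [Le, §2] proves that for a faithfully flat map $R\to R'$ of commutative noetherian rings and objects $G,Y\in D^b(R)$,
$$\operatorname{level}_G(Y)=\operatorname{level}_{R'\otimes_R G}(R'\otimes_R Y).$$
Over a finite product of rings, the level is the maximum of the levels over the factors. Hence $D^b(R)$ has uniform levels.

If $Y\in\operatorname{thick}(G)$ in $D_{sg}(R)$, then $Y\in\operatorname{thick}(G\oplus R)$ in $D^b(R)$. Thus $Y\in\langle G\oplus R\rangle_{N_Y}$ in $D^b(R)$, and so $Y\in\langle G\rangle_{N_Y}$ in $D_{sg}(R)$. Therefore $D_{sg}(R)$ has uniform levels, with the same constants.

*Proof of (1).* By Letz's theorem we may complete $R$. Write $R=Q/(f_1,\dots,f_c)$, where $(Q,\mathfrak n)$ is regular local of dimension $d+c$ and each $f_i\in\mathfrak n^2$. Then $r=d+2c$.

Let $Y$ correspond to $k$ under (3), so that $H(\mathcal E)\cong\operatorname{Ext}^*_R(k,k)$. Its degree zero part is a field that is finite over $Q$. Hence $\mathfrak n\Lambda\subset J_Y$.

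By Tate's formula [Av], the Hilbert series of $\operatorname{Ext}^*_R(k,k)$ is $(1+s)^{d+c}/(1-s^2)^c$. It has a pole of order $c$ at $s=1$. So the finitely generated $k[\chi_1,\dots,\chi_c]$-module $H(\mathcal E)$ has Krull dimension $c$, and is therefore faithful. This shows that $J_Y=\mathfrak n\Lambda$.

This ideal is generated by a regular sequence, and the quotient is regular of dimension $c$. Theorem 5.1 allows $N=c+1$. Proposition 6.2 then gives $N_k=(c+1)(d+2c+1)$.

*Proof of (2).* Take $c=0$, so that $\Lambda=R$ and $r=d$. Let $G$ be a generator. Apply Steps 1–3 of Proposition 6.2 to the object $R$, for which $J_R=0$ and $N=d+1$. They show that $z^{\otimes(d+1)}:R\to M^{\otimes(d+1)}$ is zero.

Tensoring with $Y$ shows that (4) is zero, with $N=d+1$, for every $Y\in D^b(R)$. Step 4 now gives $D^b(R)=\langle G\rangle_{(d+1)^2}$. That is, $\operatorname{gt}(G)\le d^2+2d$. ∎
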